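\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\real}{\mathbb R}
\newcommand{\com}{\mathbb C}
\newcommand{\ce}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\UMD}{\mathrm{UMD}}
\newcommand{\Mt}{\mathsf M_{t,2}}
\newcommand{\Tt}{\mathsf T_2}

\begin{document}

\title[The upper Littlewood-Paley-Stein inequality and UMD]
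{The upper Littlewood-Paley-Stein inequality does not imply the UMD property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space $X$ is UMD exactly when
$$\ce\Big\|\sum_k\e_kd_k\Big\|_X^2\approx\ce\Big\|\sum_kd_k\Big\|_X^2$$
for all $X$-valued martingale differences $(d_k)$ and independent random signs
$(\e_k)$. The upper estimate alone is called $\UMD^+$, and it has been open
since Garling's work whether $\UMD^+$ implies UMD. We show that it does not.
Our space has $\UMD^+$ constant and type $2$ constant as close to $1$ as one
wishes, but it is not of martingale type $2$. On this space the upper
Littlewood-Paley-Stein inequality for the Gaussian square function holds for
the Poisson semigroup subordinated to every symmetric diffusion semigroup,
while the lower inequality fails for the classical Poisson semigroup. It also
follows that the vector-valued Stein inequality does not imply UMD, which
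answers a question of Kalton, Lorist and Weis.

The construction starts from a dyadic version of the James tree norm. A
stopping time argument shows that its $\UMD^+$ constant is polylogarithmic in
the depth of the tree, whereas its UMD constant grows like a power of the
depth. Interpolation with a Hilbert space removes the logarithms.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Vector-valued Littlewood-Paley-Stein theory compares the $L^p$-norm of a
function with values in a Banach space $X$ with the $L^p$-norm of a square
function built from a semigroup $\{e^{-tL}\}_{t>0}$, following Stein
\cite{Stein}. One wants to know which spaces admit the upper inequality, which
admit the lower one, and how these two classes are related. For
$$G_{q,L}(f)(x)=\Big(\int_0^\infty\|tLe^{-tL}f(x)\|_X^q\,\frac{\dd t}{t}\Big)^{\frac1q}$$
the answer is known. For Poisson semigroups, the upper and lower inequalities
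correspond to martingale cotype $q$ and martingale type $q$ by the work of Xu
and of Mart\'inez, Torrea and Xu \cite{Xu1998,MTX,Xu2021}. Hong, Xu and Zhang
\cite{HXZ} proved that $\|G_{q,L}(f)\|_p$ is, up to constants, the same for all
$L$ in a large class of generators on $\real^d$, whatever $X$ is. They deduced
that the lower inequality characterizes martingale type for each such $L$.

These inequalities hold in both directions only in spaces isomorphic to Hilbert
spaces. The square function which gives a two-sided theory, and which is used
in vector-valued harmonic analysis, is the Gaussian one:
$$\G_L(f)(x)=\Big(\ce\Big\|\int_0^\infty tLe^{-tL}f(x)\,\frac{\dd W(t)}{\sqrt t}\Big\|_X^2\Big)^{\frac12},$$
where $W$ is a Brownian motion. For $X=\com$ it equals $G_{2,L}(f)$. Hyt\"onen
\cite{Hytonen} showed that the two inequalities
\begin{equation}\label{upper}
\|\G_L(f)\|_p\le C\|f\|_{L^p(X)}
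\end{equation}
and (for $f$ with no component in the fixed point space)
\begin{equation}\label{lower}
\|f\|_{L^p(X)}\le C\|\G_L(f)\|_p
\end{equation}
hold together for subordinated Poisson semigroups if and only if $X$ is UMD.
Their martingale models are
\begin{equation}\label{models}
\ce\Big\|\sum_k\e_kd_k\Big\|_X^p\le C^p\,\ce\Big\|\sum_kd_k\Big\|_X^p
\quad\text{and}\quad
\ce\Big\|\sum_kd_k\Big\|_X^p\le C^p\,\ce\Big\|\sum_k\e_kd_k\Big\|_X^p .
\end{equation}
These properties were introduced by Garling \cite{Garling} and are now called
$\UMD^+$ and $\UMD^-$, respectively. Their conjunction is UMD.

The lower inequality alone is strictly weaker than UMD, since $\ell^1$ is
$\UMD^-$. For the upper inequality the corresponding question has remained open
since \cite{Garling}; see also \cite{Geiss,Veraar}:
\begin{center}
\emph{Is every $\UMD^+$ space a UMD space?}
\end{center}
Garling proved that $\UMD^+$ spaces are superreflexive. Geiss \cite{Geiss}
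separated the two properties for operators, and so excluded a linear bound
between the constants. Kalton, Lorist and Weis \cite[Section 2.4]{KLW} gave a
positive answer for Banach function spaces. They also asked whether, for general
$X$, the $R$-sectoriality of the Poisson generator on $L^p(X)$ implies UMD. Van
Neerven \cite{vN} recently identified this with the question of whether the
vector-valued Stein inequality, a consequence of $\UMD^+$, implies UMD.

We answer all of these questions in the negative. Write $\beta_p^+(X)$ and
$\beta_p^-(X)$ for the best constants in \eqref{models}, and $\Tt(X)$ for the
Rademacher type $2$ constant. The following is our main theorem.

\begin{thm}\label{main}
For every $\delta>0$ there is a separable Banach space $X$ such that
\begin{enumerate}[\rm(i)]
\item $\beta_2^+(X)\le1+\delta$ and $\Tt(X)\le1+\delta$;
\item $X$ is of martingale type $q$ for all $1<q<2$, and of martingale cotype
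$q$ for all $2<q<\infty$;
\item $X$ is not of martingale type $2$.
\end{enumerate}
In particular, $X$ is $\UMD^+$ but not $\UMD^-$, and hence not UMD.
\end{thm}

Thus no bound of the UMD constant by a function of the $\UMD^+$ constant is
possible, even when the latter is close to $1$.

Let us describe the proof. We put a norm $E_N$ on the functions on a binary tree
of depth $n=2^N$. It is a dyadic variant of the norm of James's tree space
\cite{James}, and it is built from maxima of sums along segments of the tree. A
martingale which walks down a random branch shows that $E_N$ is far from having
martingale type $2$. Separating type from martingale type is how Pisier
\cite{Pisier1975} obtained the first superreflexive space without UMD, and
random sums in spaces of James type were studied in \cite{PX,Geiss}.

The main step is the estimate $\beta_2^+(E_N)\lesssim(N+1)^{5/2}$. The norm
contains a maximum over $2^n$ branches, so a union bound would lose a power of
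$n$. However, up to a negligible error, a martingale activates only polynomially
many vertices, and it activates them at stopping times. After the activation of
a segment, the sum along it is a scalar martingale to which the classical
inequalities apply. What happened before its activation is charged to shorter
segments, by the binary splitting familiar from the Rademacher-Menshov theorem.
The result is an exponential gap between $\beta_2^+(E_N)$ and $\beta_2^-(E_N)$.
Such a gap survives interpolation with a Hilbert space, even when the parameter
is so small that the first constant becomes nearly $1$.

Theorem \ref{main} gives the corresponding separation for semigroups. We call
$L$ \emph{admissible} if it belongs to the class of \cite{HXZ}, which is recalled
in Section \ref{Applications}. The generator $\sqrt\Delta$ of the classical
Poisson semigroup on $\real^d$ is admissible.

\begin{thm}\label{LPS}
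Let $X$ be as in Theorem \ref{main} and $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item There is a constant $C$ such that \eqref{upper} holds with $L=\sqrt A$ for
every symmetric diffusion semigroup $\{e^{-tA}\}_{t>0}$. In particular it holds
for $L=\sqrt\Delta$ on $\real^d$, uniformly in $d$.
\item If $L$ is an admissible operator on $\real^d$, then there is no constant
$C$ such that \eqref{lower} holds for all $f\in C_c(\real^d)\otimes X$.
\end{enumerate}
\end{thm}

The consequences for the Stein inequality and for $R$-sectoriality are given in
Corollary \ref{Steincor}.

Section \ref{Preliminaries} collects the known facts that we use. The tree spaces
are defined and estimated in Section \ref{Tree}. Theorem \ref{main} is proved in
Section \ref{Proof}, and the applications in Section \ref{Applications}.

\medskip
\noindent{\bf Notation.} All spaces are complex; the underlying real space of $X$
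gives a real example. We write $A\lesssim B$ if $A\le CB$ with an absolute
constant $C$, and indicate by subscripts any parameters on which $C$ depends.
The symbol $\approx$ stands for a two-sided estimate. The letters $\e_k$ and
$\gamma_k$ denote Rademacher and standard Gaussian sequences, independent of
everything else, and $\ce_\e$ is the expectation in the signs only.

\section{Preliminaries}\label{Preliminaries}

\subsection{Martingale constants}
Let $\F_1\subset\dots\subset\F_m$ be a filtration on a probability space
$(\Omega,\pr)$, with conditional expectations $\ce_k$, and put $\ce_0=0$. For
$f\in L^p(\Omega;X)$ we write $f_k=\ce_kf$ and $d_k=f_k-f_{k-1}$. The constants
$\beta_p^\pm(X)$, $1<p<\infty$, are the best ones in \eqref{models} over all such
data. The UMD constant $\beta_p(X)$ is the best constant in
$\|\sum\pm d_k\|_{L^p(X)}\le C\|\sum d_k\|_{L^p(X)}$, so that
$\beta_p^\pm(X)\le\beta_p(X)$. Finiteness of each of the three constants is
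independent of $p$. If one of $X$, $X^*$ is $\UMD^+$, then the other is $\UMD^-$.
See \cite{Garling} and \cite[Section 4.2]{HNVW1}.

The space $X$ is of martingale type $q$ if
$\ce\|\sum d_k\|^q\le C^q\sum\ce\|d_k\|^q$ always holds, and of martingale cotype
$q$ if $\sum\ce\|d_k\|^q\le C^q\ce\|\sum d_k\|^q$ always holds. The martingale
type $2$ constant is denoted by $\Mt(X)$. The constant $\Tt(X)$ is the best one
in $\ce\|\sum\e_kx_k\|^2\le C^2\sum\|x_k\|^2$. Directly from the definitions,
\begin{equation}\label{MT}
\Mt(X)\le\beta_2^-(X)\,\Tt(X).
\end{equation}

\begin{lemma}\label{known}
Let $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item If $a^1,\dots,a^J\in\com^m$ have Euclidean norms at most $\sigma$, then
$$\Big(\ce\max_{j\le J}\Big|\sum_k\e_ka^j_k\Big|^2\Big)^{\frac12}\lesssim\sigma\sqrt{\log(2J)}.$$
\item If $H$ is a Hilbert space, then
$\|(\sum_k\|d_k\|_H^2)^{1/2}\|_p\lesssim_p\|f\|_{L^p(H)}$.
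\item For any finite family of scalar functions $h_i$,
$$\Big\|\Big(\sum_i\max_k|\ce_kh_i|^2\Big)^{\frac12}\Big\|_p\lesssim_p\Big\|\Big(\sum_i|h_i|^2\Big)^{\frac12}\Big\|_p.$$
\item For $2\le q<\infty$ one has $\beta_p(\ell^2(\ell^q))\lesssim_pq$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Khintchine's inequality with exponent $2+\log J$. Part (ii)
is Burkholder's inequality, and (iii) is the $\ell^2$-valued Doob inequality
\cite[Section 3.2]{HNVW1}. For (iv), recall that $\beta_q(\ell^q)=q-1$, and that
$\beta_r(Y)\lesssim(r/s+r'/s')\beta_s(Y)$ for every space $Y$ and all
$1<r,s<\infty$ \cite[Theorem 4.2.3]{HNVW1}. Hence $\beta_2(\ell^q)\lesssim q$. By
Fubini's theorem $\beta_2(\ell^2(\ell^q))=\beta_2(\ell^q)$, and we change the
exponent once more.
\end{proof}

\subsection{Interpolation and direct sums}
\begin{lemma}\label{interp}
Let $H$ and $E$ be the same finite-dimensional vector space with two norms, the
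first one Hilbertian, and let $0<\theta<1$. Then
$$\beta_2^+([H,E]_\theta)\le\beta_2^+(E)^\theta,\qquad\Tt([H,E]_\theta)\le\Tt(E)^\theta.$$
Moreover, each of the constants $\beta_2^+$, $\Tt$, $\Mt$ of an $\ell^2$-sum of
Banach spaces is the supremum of the corresponding constants of the summands.
\end{lemma}

\begin{proof}
The first two constants are suprema of norms of the linear maps
$f\mapsto\sum\e_kd_k$ and $(x_k)\mapsto\sum\e_kx_k$, acting between vector-valued
$L^2$-spaces. For $H$ these maps are contractions. Complex interpolation commutes
isometrically with the formation of $L^2$-spaces \cite[Section 2.2]{HNVW1}, which
gives the first assertion. The second follows by adding the squared inequalities.
\end{proof}

\subsection{Gaussian square functions}\label{gamma}
For $F:(0,\infty)\to Y$ let $\|F\|_{\gamma(Y)}$ be the $L^2$-norm of
$\int_0^\infty F(t)t^{-1/2}\dd W(t)$. We use the following facts from
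\cite[Chapters 7 and 9]{HNVW2}.
\begin{enumerate}[\rm(a)]
\item The norms of $\gamma(L^p(X))$ and $L^p(\gamma(X))$ are equivalent, with
constants depending only on $p$.
\item If $X$ has type $2$, then
$\|F\|_{\gamma(X)}\lesssim\Tt(X)(\int_0^\infty\|F(t)\|_X^2\dd t/t)^{1/2}$.
\item If the sets $I_j$ are disjoint and $\int_{I_j}\dd t/t\le1$, then
$\|\sum\one_{I_j}y_j\|_{\gamma(Y)}^2\le\ce\|\sum\gamma_jy_j\|^2$.
\item If $Y$ has finite cotype, then Gaussian and Rademacher sums in $Y$ have
comparable moments, and
$\|F\|_{\gamma(Y)}=\sup_J\|F\one_{[2^{-J},2^J)}\|_{\gamma(Y)}$.
\end{enumerate}

\section{The tree spaces and two key estimates}\label{Tree}

\subsection{The spaces}
Fix an integer $N\ge0$ and let $n=2^N$. Let
$$\T_N=\bigcup_{i=1}^n\{-1,1\}^i$$
be the set of nonempty words of length at most $n$, called \emph{vertices}. We
write $v\preceq u$ if $v$ is an initial part of $u$, possibly $u$ itself. For
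$x\in\{-1,1\}^n$ let $x|_i$ be its initial part of length $i$, and put
$$x(i,j]=\{x|_h:\ i<h\le j\},\qquad0\le i\le j\le n.$$
The sets $x(0,n]$ are the \emph{branches}. A \emph{segment of order} $l$, where
$0\le l\le N$, is a set of the form $x(a2^l,(a+1)2^l]$ with $a$ an integer. Its
\emph{base} is the word $x|_{a2^l}$, which may be empty. A \emph{block} is the
collection of all segments with a given order and a given base. There is exactly
one block $Q_0$ of order $N$, and it consists of all the branches. Note that
\begin{equation}\label{oneseg}
\text{a branch contains at most one segment from each block.}
\end{equation}

\begin{definition}
For $y:\T_N\to\com$ and $S\subset\T_N$ put $y(S)=\sum_{v\in S}y(v)$. For a block
$Q$ put $\|y\|_Q=\max_{S\in Q}|y(S)|$. The spaces $E_N$ and $H_N$ are
$\com^{\T_N}$ with the norms
$$\|y\|_{E_N}=\Big(\sum_Q\|y\|_Q^2\Big)^{\frac12},\qquad
\|y\|_{H_N}=\Big(\sum_{v\in\T_N}|y(v)|^2\Big)^{\frac12},$$
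where the first sum is over all blocks of all orders.
\end{definition}

A block of order $0$ consists of two siblings, so
\begin{equation}\label{HE}
\|y\|_{H_N}\le\sqrt2\,\|y\|_{E_N}.
\end{equation}
The construction is self-similar. If $Q$ has order $l$ and base $w$, define
$y^Q:\T_l\to\com$ by $y^Q(v)=y(wv)$. This identifies $Q$ with the top block of
$\T_l$, and the blocks lying inside $w\T_l$ with the blocks of $\T_l$. For fixed
$l$ the sets $w\T_l$ form a partition of $\T_N$. Hence a block lies inside at
most one such set for each $l$, and
\begin{equation}\label{selfsim}
\sum_{l=0}^N\ \sum_{Q\text{ of order }l}\|y^Q\|_{E_l}^2\le(N+1)\|y\|_{E_N}^2.
\end{equation}
This will reduce all upper estimates to the seminorm $\|\cdot\|_{Q_0}$.

\subsection{An estimate for Rademacher sums}
Let $y_1,\dots,y_m\in\com^{\T_N}$ and $\lambda>0$. The \emph{activation time} of a
vertex $v$ is
\begin{equation}\label{tau}
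\tau(v)=\min\Big\{k\le m:\ \sum_{j\le k}|y_j(u)|^2>\lambda^2n^{-4}\ \text{ for some }u\succeq v\Big\},
\end{equation}
with $\min\emptyset=\infty$. Thus $v\preceq u$ implies $\tau(v)\le\tau(u)$. For a
segment $S$, let $\tau(S)$ be the activation time of its last vertex.

\begin{lemma}\label{det}
Suppose that $\sum_k\|y_k\|_{H_N}^2\le\lambda^2$. Then at most $n^5$ vertices have
a finite activation time, and
\begin{equation}\label{detineq}
\Big(\ce_\e\Big\|\sum_k\e_ky_k\Big\|_{Q_0}^2\Big)^{\frac12}
\le C_0\lambda+C_0(N+1)\Big(\sum_Q\max_{S\in Q}\sum_{k\ge\tau(S)}|y_k(S)|^2\Big)^{\frac12},
\end{equation}
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
At most $n^4$ vertices $u$ satisfy $\sum_j|y_j(u)|^2>\lambda^2n^{-4}$, and each of
them has at most $n$ predecessors, itself included. This proves the first claim.

For $x\in\{-1,1\}^n$ let $i_k(x)$ be the largest $i$ with $\tau(x|_i)\le k$, and
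let $i_k(x)=0$ if there is none. Since $\tau$ is monotone along branches,
$\tau(x|_i)\le k$ holds exactly for $i\le i_k(x)$. We split the sum over the
branch as $y_k(x(0,n])=a_k(x)+b_k(x)$, where
$$a_k(x)=\sum_{v\in x(0,n]}\one_{\{k<\tau(v)\}}\,y_k(v),\qquad b_k(x)=y_k\big(x(0,i_k(x)]\big).$$

By \eqref{tau}, $\sum_{k<\tau(v)}|y_k(v)|^2\le\lambda^2n^{-4}$ for every $v$. So
the Euclidean norm of $(a_k(x))_k$ is at most $n\cdot\lambda n^{-2}$. There are
$2^n$ branches, and Lemma \ref{known}(i) gives
\begin{equation}\label{apart}
\Big(\ce_\e\max_x\Big|\sum_k\e_ka_k(x)\Big|^2\Big)^{\frac12}\lesssim\sqrt n\cdot\lambda n^{-1}\le\lambda.
\end{equation}

The sequence $(b_k(x))_k$ depends on $x$ only through the word $x|_{i_m(x)}$, which
is either empty or a vertex with finite activation time. Hence there are at most
$n^5+1$ different such sequences, and Lemma \ref{known}(i) gives
\begin{equation}\label{bpart}
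\Big(\ce_\e\max_x\Big|\sum_k\e_kb_k(x)\Big|^2\Big)^{\frac12}\lesssim\sqrt{N+1}\,\max_x\Big(\sum_k|b_k(x)|^2\Big)^{\frac12}.
\end{equation}
The binary expansion of $i_k(x)$ splits $x(0,i_k(x)]$ into at most $N+1$ segments.
Each of these segments $S$ is contained in the branch $x(0,n]$ and satisfies
$\tau(S)\le k$. By the Cauchy-Schwarz inequality,
$$|b_k(x)|^2\le(N+1)\sum_{S\subset x(0,n]}\one_{\{\tau(S)\le k\}}|y_k(S)|^2,$$
where $S$ runs over segments. We sum in $k$ and use \eqref{oneseg} to obtain
$$\sum_k|b_k(x)|^2\le(N+1)\sum_Q\max_{S\in Q}\sum_{k\ge\tau(S)}|y_k(S)|^2.$$
Together with \eqref{apart} and \eqref{bpart}, this proves \eqref{detineq}.
\end{proof}

\subsection{An estimate for martingales}
The next lemma bounds the last term of \eqref{detineq} when the $y_k$ are
martingale differences. The point is to label the segments of a block by the
order in which they are activated, rather than by their position in the tree.
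Only polynomially many labels are then needed.

\begin{lemma}\label{mart}
Let $1<p<\infty$ and $f\in L^p(\Omega;E_N)$. For each segment $S$ let $\tau(S)$ be
a stopping time with values in $\{1,\dots,m,\infty\}$. Let $\Omega_0$ be the event
that every block contains at most $n^5$ segments with $\tau(S)<\infty$, and put
$$Y=\Big(\sum_Q\max_{S\in Q}\sum_{k\ge\tau(S)}|d_k(S)|^2\Big)^{\frac12}.$$
Then $\|\one_{\Omega_0}Y\|_p\lesssim_p(N+1)\|f\|_{L^p(E_N)}$.
\end{lemma}

\begin{proof}
Put $f_Q^*=\max_k\|f_k\|_Q$ and $f^*=(\sum_Q(f_Q^*)^2)^{1/2}$. Since
$\|f_k\|_Q\le\ce_k\|f\|_Q$, Lemma \ref{known}(iii) gives
\begin{equation}\label{Doob}
\|f^*\|_p\lesssim_p\|f\|_{L^p(E_N)}.
\end{equation}
For $S\in Q$, the term $k=\tau(S)$ in the definition of $Y$ is at most
$(2f_Q^*)^2$. Therefore $Y\le2f^*+Y_1$, where
$$Y_1=\Big(\sum_Q\max_{S\in Q}\sum_{k>\tau(S)}|d_k(S)|^2\Big)^{\frac12}.$$

In each block $Q$, list the segments by increasing value of $\tau(S)$, breaking
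ties by a fixed deterministic order. Let $\rho(S)\in\{1,2,\dots\}$ be the position
of $S$ in this list. On $\{\tau(S)\le k\}$, the segments listed before $S$ are
determined by time $k$. Hence $\{\tau(S)\le k,\ \rho(S)=i\}\in\F_k$.

Let $K=n^5$ and $q=5N+2$, so that $K^{1/q}\le2$. Let $Z$ be the $\ell^2$-sum of
copies of $\ell^q_K$ indexed by the blocks. Define $Z$-valued functions $D_k$ by
$$D_k(Q,i)=\sum_{S\in Q}\one_{\{\tau(S)\le k-1,\ \rho(S)=i\}}\,d_k(S),\qquad1\le i\le K.$$
The indicators are $\F_{k-1}$-measurable, so $(D_k)$ is a martingale difference
sequence. The sum $\sum_kD_k(Q,i)$ equals $f_m(S)-f_{\tau(S)}(S)$ if there is
$S\in Q$ with $\rho(S)=i$ and $\tau(S)<\infty$, and it vanishes otherwise. Its
modulus is at most $2f_Q^*$, whence
\begin{equation}\label{Dsum}
\Big\|\sum_kD_k\Big\|_Z\le2K^{\frac1q}f^*\le4f^*.
\end{equation}
On $\Omega_0$, every segment with $\tau(S)<\infty$ has $\rho(S)\le K$. So on this
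event
$$Y_1^2=\sum_Q\max_{i\le K}\sum_k|D_k(Q,i)|^2
=\sum_Q\max_{i\le K}\ce_\e\Big|\sum_k\e_kD_k(Q,i)\Big|^2
\le\ce_\e\Big\|\sum_k\e_kD_k\Big\|_Z^2.$$
The Kahane-Khintchine inequality, Lemma \ref{known}(iv) and \eqref{Dsum} now yield
$$\|\one_{\Omega_0}Y_1\|_p\lesssim_p\Big(\ce\Big\|\sum_k\e_kD_k\Big\|_Z^p\Big)^{\frac1p}
\lesssim_pq\Big\|\sum_kD_k\Big\|_{L^p(Z)}\lesssim(N+1)\|f^*\|_p.$$
The conclusion follows from \eqref{Doob}.
\end{proof}

Combining the two lemmas gives the upper bounds that we need.

\begin{thm}\label{treebound}
For all $N\ge0$,
$$\beta_2^+(E_N)\lesssim(N+1)^{\frac52}\qquad\text{and}\qquad\Tt(E_N)\lesssim(N+1)^{\frac32}.$$
\end{thm}

\begin{proof}
Fix a filtration. For $f\in L^p(\Omega;E_N)$ put
$$R(f)=\Big(\ce_\e\Big\|\sum_k\e_kd_k\Big\|_{Q_0}^2\Big)^{\frac12},\qquad
s=\Big(\sum_k\|d_k\|_{H_N}^2\Big)^{\frac12}.$$
By Lemma \ref{known}(ii) and \eqref{HE}, $\|s\|_p\lesssim_p\|f\|_{L^p(E_N)}$.

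Let $\lambda>0$, and define $\tau$ by \eqref{tau} with $y_k=d_k(\omega)$. Each
$\tau(S)$ is a stopping time. Let $Y$ and $\Omega_0$ be as in Lemma \ref{mart}. A
segment in a given block is determined by its last vertex, so Lemma \ref{det}
shows that $\{s\le\lambda\}\subset\Omega_0$ and that
$$R(f)\le C_0\lambda+C_0(N+1)\one_{\Omega_0}Y\qquad\text{on }\{s\le\lambda\}.$$
Although $Y$ and $\Omega_0$ depend on $\lambda$, the bound in Lemma \ref{mart} does
not. Chebyshev's inequality gives
\begin{align*}
\pr\big(R(f)>2C_0\lambda\big)&\le\pr(s>\lambda)+\pr\big((N+1)\one_{\Omega_0}Y>\lambda\big)\\
&\lesssim_p\lambda^{-p}(N+1)^{2p}\|f\|_{L^p(E_N)}^p.
\end{align*}
The operator $R$ is sublinear. Marcinkiewicz interpolation between $p=3/2$ and
$p=3$ yields
\begin{equation}\label{top}
\ce\Big\|\sum_k\e_kd_k\Big\|_{Q_0}^2\lesssim(N+1)^4\,\ce\|f\|_{E_N}^2.
\end{equation}
For each block $Q$, of order $l$ say, apply \eqref{top} on the tree $\T_l$ to the
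function $f^Q$. Summing over $Q$ and using \eqref{selfsim}, we get
$$\ce\Big\|\sum_k\e_kd_k\Big\|_{E_N}^2\lesssim(N+1)^5\,\ce\|f\|_{E_N}^2.$$
Taking $f=f_m$ proves the first estimate.

For the second, let $y_1,\dots,y_m\in E_N$, not all zero, and apply Lemma
\ref{det} with $\lambda^2=\sum_k\|y_k\|_{H_N}^2$. The sum over $Q$ in
\eqref{detineq} is at most $\sum_k\|y_k\|_{E_N}^2$. By \eqref{HE},
$$\ce\Big\|\sum_k\e_ky_k\Big\|_{Q_0}^2\lesssim(N+1)^2\sum_k\|y_k\|_{E_N}^2.$$
We pass from $Q_0$ to $E_N$ by \eqref{selfsim} as before.
\end{proof}

\section{Proof of the main theorem}\label{Proof}

For $0<\theta<1$ let $E_{N,\theta}=[H_N,E_N]_\theta$, and let $E_{N,1}=E_N$. We first
check that a power of $n$ in the martingale type constant survives interpolation.

\begin{lemma}\label{lowerbound}
For $0<\theta\le1$,
$$\Mt(E_{N,\theta})\ge\frac1{\sqrt2}\Big(\frac{2^N}{N+1}\Big)^{\frac\theta2}.$$
\end{lemma}

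\begin{proof}
Let $x=(x_1,\dots,x_n)$ be uniformly distributed on $\{-1,1\}^n$, and let $(e_v)$
be the unit vector basis of $\com^{\T_N}$. Put
$$d_k=e_{(x_1,\dots,x_{k-1},x_k)}-e_{(x_1,\dots,x_{k-1},-x_k)},\qquad1\le k\le n.$$
This is a martingale difference sequence for the coordinate filtration. The two
vertices in the support of $d_k$ are siblings. They meet exactly one block of
each order, and no segment contains both. Hence $\|d_k\|_{E_N}=\sqrt{N+1}$. Since
also $\|d_k\|_{H_N}=\sqrt2$, we have
\begin{equation}\label{dk}
\|d_k\|_{E_{N,\theta}}\le\|d_k\|_{H_N}^{1-\theta}\|d_k\|_{E_N}^\theta\le\sqrt2\,(N+1)^{\frac\theta2}.
\end{equation}
For fixed $x$, the functional $y\mapsto y(x(0,n])$ has norm $\sqrt n$ on $H_N$ and
norm at most $1$ on $E_N$. So its norm on $E_{N,\theta}$ is at most
$n^{(1-\theta)/2}$. It takes the value $n$ at $\sum_kd_k(x)$. Therefore
$$\Big\|\sum_{k=1}^nd_k(x)\Big\|_{E_{N,\theta}}\ge n^{\frac{1+\theta}2}\qquad\text{for every }x.$$
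Comparison with \eqref{dk} proves the lemma.
\end{proof}

\begin{remark}
By \eqref{MT}, Theorem \ref{treebound} and the case $\theta=1$ of Lemma
\ref{lowerbound}, the spaces $E_N$ themselves satisfy
$$\beta_2^+(E_N)\lesssim(N+1)^{\frac52},\qquad
\beta_2(E_N)\ge\beta_2^-(E_N)\gtrsim\frac{2^{N/2}}{(N+1)^2}.$$
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
For $N\ge2$ let $\theta_N=N^{-1/2}$ and $X_N=E_{N,\theta_N}$. By Theorem
\ref{treebound} and Lemma \ref{interp}, there is an absolute constant $C$ such that
$$\max\{\beta_2^+(X_N),\Tt(X_N)\}\le\big(C(N+1)^{\frac52}\big)^{1/\sqrt N}.$$
The right-hand side tends to $1$. Choose $N_0$ so that it is at most $1+\delta$ for
all $N\ge N_0$, and define
$$X=\Big(\bigoplus_{N\ge N_0}X_N\Big)_{\ell^2}.$$
Then (i) follows from Lemma \ref{interp}. By Lemma \ref{lowerbound},
$$\Mt(X_N)\ge\frac1{\sqrt2}\,2^{\sqrt N/2}(N+1)^{-1/(2\sqrt N)}\longrightarrow\infty,$$
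which proves (iii). In view of \eqref{MT}, $\beta_2^-(X)=\infty$, so $X$ is neither
$\UMD^-$ nor UMD.

To prove (ii), fix $0<\eta<1$. When $\theta_N<\eta$, the reiteration theorem gives
$X_N=[H_N,E_{N,\theta_N/\eta}]_\eta$ isometrically. Hence a subspace of $X$ of finite
codimension has the form $[H,V]_\eta$, where $H$ is a Hilbert space and $V$ is a
Banach space. The map $(h_k)\mapsto\sum_k(\ce_k-\ce_{k-1})h_k$ has norm at most $1$
from $\ell^2(L^2(H))$ to $L^2(H)$, and at most $2$ from $\ell^1(L^1(V))$ to $L^1(V)$.
So $[H,V]_\eta$ is of martingale type $2/(1+\eta)$. The map $f\mapsto(d_k)$ has norm
at most $1$ from $L^2(H)$ to $\ell^2(L^2(H))$, and at most $2$ from $L^\infty(V)$ to
$\ell^\infty(L^\infty(V))$. So $[H,V]_\eta$ is of martingale cotype $2/(1-\eta)$. A
finite-dimensional summand affects neither property, and $\eta$ is arbitrary.
\end{proof}

\section{Applications}\label{Applications}

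\subsection{Littlewood-Paley-Stein inequalities}
A \emph{symmetric diffusion semigroup} in the sense of \cite{Stein} is a semigroup
$T_t=e^{-tA}$ on a $\sigma$-finite measure space which is contractive on every
$L^p$, $1\le p\le\infty$, strongly continuous and selfadjoint on $L^2$, positive,
and satisfies $T_t1=1$. Its subordinated Poisson semigroup is
\begin{equation}\label{subord}
P_t=e^{-t\sqrt A}=\int_0^\infty\varphi(s)T_{t^2s}\dd s,\qquad
\varphi(s)=\frac1{2\sqrt\pi}\,s^{-\frac32}e^{-\frac1{4s}}.
\end{equation}

An operator $L$ is \emph{admissible} if it is sectorial of type less than $\pi/2$
on $L^2(\real^d)$ and the kernel $K_t(x,y)$ of $e^{-tL}$ has the following
properties for some $0<a,b\le1$ and $c>0$. It has integral $1$ in each variable,
it satisfies $|K_t(x,y)|\le ct^a(t+|x-y|)^{-d-a}$, and
$$|K_t(x+h,y)-K_t(x,y)|+|K_t(x,y+h)-K_t(x,y)|\le\frac{c\,|h|^bt^a}{(t+|x-y|)^{d+a+b}}$$
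for $2|h|\le t+|x-y|$. We need the following known result.

\begin{thm}[\cite{MTX,HXZ}]\label{Lusin}
Let $L$ be admissible and $1<p<\infty$. If
$\|f\|_{L^p(X)}\le C\|G_{2,L}(f)\|_p$ for all $f\in C_c(\real^d)\otimes X$, then $X$
is of martingale type $2$.
\end{thm}

For $L=\sqrt\Delta$ this is proved in \cite{MTX}. The general case follows from the
equivalence $\|G_{2,L}(f)\|_p\approx_{p,L}\|G_{2,\sqrt\Delta}(f)\|_p$ contained in
\cite[Theorem 1.1]{HXZ}.

The upper inequality is obtained by Stein's method, through Rota's dilation, as in
\cite{Stein,MTX,Hytonen}. We give the argument to show that it uses only $\UMD^+$.

\begin{lemma}\label{Rota}
Let $X$ be $\UMD^+$, let $1<p<\infty$, and let $\{T_t\}$ be a symmetric diffusion
semigroup. For all $r,s>0$ and every finite sum over $j\in\mathbb Z$,
$$\Big(\ce\Big\|\sum_j\e_j(T_{4^jrs}-T_{4^jr})f\Big\|_{L^p(X)}^p\Big)^{\frac1p}
\le(1+|\log s|)\,\beta_p^+(X)\|f\|_{L^p(X)}.$$
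\end{lemma}

\begin{proof}
We first show that if $0<a_1\le b_1\le a_2\le\dots\le a_J\le b_J$, then
\begin{equation}\label{disjoint}
\Big(\ce\Big\|\sum_{j=1}^J\e_j(T_{a_j}-T_{b_j})f\Big\|_{L^p(X)}^p\Big)^{\frac1p}\le\beta_p^+(X)\|f\|_{L^p(X)}.
\end{equation}
By strong continuity we may assume that all the times are integer multiples of some
$2h>0$. Rota's theorem \cite[Chapter IV]{Stein} gives a larger measure space, a
decreasing sequence of $\sigma$-finite $\sigma$-algebras with conditional expectations
$\mathsf E_k$, and a conditional expectation $\widehat{\mathsf E}$ onto the original
space, such that $T_{2kh}f=\widehat{\mathsf E}\,\mathsf E_kf$. Sample the reversed
martingale $(\mathsf E_kf)$ at the indices $a_j/2h$ and $b_j/2h$. The sum in
\eqref{disjoint} is the image under $\widehat{\mathsf E}$ of a part of its randomized sum
of differences. Neither deleting terms from a Rademacher sum nor applying
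$\widehat{\mathsf E}$ increases the norm. The $\UMD^+$ inequality extends to this setting
by cutting the space into sets of finite measure from the smallest $\sigma$-algebra
involved. This proves \eqref{disjoint}.

Now divide the interval with endpoints $1$ and $s$ into at most $1+|\log s|$ intervals
$[a,b]$ with $b\le4a$. For each of them, \eqref{disjoint} applies to the times $4^jra$
and $4^jrb$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LPS}]
(i) By Theorem \ref{main}(ii), $X$ has finite cotype. So does $L^p(X)$, with constants
independent of the measure space. Put $F_1(t)=t\partial_tP_tf$ and $F_2(t)=tF_1'(t)$.
Differentiation of \eqref{subord} gives
$$F_i(t)=\int_0^\infty\kappa_i(s)\,(T_{t^2s}-T_{t^2})f\dd s,\qquad
\kappa_1=-2(s\varphi)',\quad\kappa_2=-2(s\kappa_1)',$$
where we used $\int\kappa_i=0$. Both functions $\kappa_i(s)(1+|\log s|)$ are integrable.
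By Lemma \ref{Rota}, the Kahane-Khintchine inequality and fact (d) of Section
\ref{gamma},
\begin{equation}\label{discrete}
\Big(\ce\Big\|\sum_{j=-J}^{J-1}\gamma_jF_i(2^jr)\Big\|_{L^p(X)}^2\Big)^{\frac12}\lesssim_{p,X}\|f\|_{L^p(X)},\qquad i=1,2,
\end{equation}
uniformly in $r>0$ and $J$. The fundamental theorem of calculus on each interval
$[2^j,2^{j+1})$ shows that
$$F_1\one_{[2^{-J},2^J)}=\sum_{j=-J}^{J-1}\one_{[2^j,2^{j+1})}F_1(2^j)
+\int_1^2\sum_{j=-J}^{J-1}\one_{[2^jr,2^{j+1})}F_2(2^jr)\,\frac{\dd r}r.$$
By (c) and \eqref{discrete}, the $\gamma(L^p(X))$-norm of the left-hand side is at most
a constant times $\|f\|_{L^p(X)}$. We let $J\to\infty$ by (d) and apply (a). This gives
\eqref{upper} with a constant depending only on $p$ and $X$.

(ii) Since $X$ has type $2$, fact (b) gives $\G_L(f)\lesssim\Tt(X)\,G_{2,L}(f)$ pointwise.
If \eqref{lower} held, Theorem \ref{Lusin} would show that $X$ is of martingale type $2$.
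This contradicts Theorem \ref{main}(iii).
\end{proof}

\subsection{The Stein inequality and $R$-sectoriality}
A Banach space $Y$ has the \emph{Stein property} if there is a constant $C$ such that
$$\ce\Big\|\sum_k\e_k\ce_kh_k\Big\|_{L^2(Y)}^2\le C^2\,\ce\Big\|\sum_k\e_kh_k\Big\|_{L^2(Y)}^2$$
for all finite filtrations and all $h_k\in L^2(Y)$. Bourgain \cite{Bourgain} showed that
$\UMD^+$ implies this property; see also \cite[Theorem 4.2.23]{HNVW1}. By van Neerven
\cite{vN}, the Stein property is equivalent to the dimension-free $R$-sectoriality of
the Laplacian, and to that of the Poisson generator, on $L^p(\real^d;Y)$ for
$1<p<\infty$.

\begin{corollary}\label{Steincor}
Let $X$ be as in Theorem \ref{main}. The superreflexive space $Y=X\oplus X^*$ has the
Stein property, but it is neither $\UMD^+$ nor $\UMD^-$. In particular, the Laplacian and
the Poisson generator are $R$-sectorial on $L^p(\real^d;Y)$ for every $1<p<\infty$,
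uniformly in $d$, although $Y$ is not UMD.
\end{corollary}

\begin{proof}
The space $X$ has the Stein property because it is $\UMD^+$. It has type $2$, so it is
$K$-convex, and $R$-boundedness on $L^2(X)$ passes to the adjoint operators
\cite[Section 8.4]{HNVW2}. Hence $X^*$ has the Stein property, and so does $Y$. Since $X$
is not $\UMD^-$, its dual is not $\UMD^+$. Both properties pass to subspaces, so $Y$ has
neither. Finally, $X$ and $X^*$ are superreflexive by Theorem \ref{main}(ii).
\end{proof}

This is the negative answer to the question of \cite{KLW} mentioned in the introduction.
It also shows that the Stein property is strictly weaker than $\UMD^+$.

\end{document}
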